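\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}\nc{\dg}{\dot{\mathfrak g}}\nc{\fh}{\mathfrak h}
\nc{\fa}{\mathfrak a}\nc{\fb}{\mathfrak b}\nc{\fl}{\mathfrak l}
\nc{\fm}{\mathfrak m}\nc{\fn}{\mathfrak n}\nc{\ft}{\mathfrak t}
\nc{\fsl}{\mathfrak{sl}}\nc{\fgl}{\mathfrak{gl}}\nc{\fso}{\mathfrak{so}}
\nc{\fsp}{\mathfrak{sp}}\nc{\osp}{\mathfrak{osp}}\nc{\psl}{\mathfrak{psl}}
\nc{\CO}{\mathcal O}\nc{\cC}{\mathcal C}\nc{\cD}{\mathcal D}
\nc{\ZZ}{\mathbb Z}\nc{\QQ}{\mathbb Q}\nc{\RR}{\mathbb R}\nc{\CC}{\mathbb C}
\nc{\ol}{\overline}\nc{\ve}{\varepsilon}\nc{\vt}{\vartheta}
\nc{\ad}{\operatorname{ad}}\nc{\Ree}{\operatorname{Re}}
\nc{\pr}[2]{\langle #1,{#2}^{\vee}\rangle}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

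\begin{document}
\setcounter{section}{-1}

\title[Rationality in the category $\CO$]{Affine vertex superalgebras
which are rational in the category $\CO$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all non-critical levels at which the simple affine vertex
superalgebra of a basic classical Lie superalgebra is rational in the
category $\CO$. Besides the known examples, the answer contains infinite
series of levels for $\osp(m|2n)$, $F(4)$, $G(3)$ and $D(2|1;a)$. For Lie
algebras and for $\osp(1|2n)$ we obtain the converse of Arakawa's Theorem.
We also describe the maximal ideal of the vacuum module and the simple
modules in $\CO$ at every admissible level.
\end{abstract}
\maketitle

\section{Introduction}
The purpose of this paper is to decide when a simple affine vertex
superalgebra is rational in the category $\CO$. Let $\dg$ be a simple Lie
algebra or a simple basic classical Lie superalgebra, let $\fg=\dg^{(1)}$
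and let $k\ne-h^\vee$. The simple vertex superalgebra $V_k(\fg)$ is
{\em rational in $\CO$} if its modules in $\CO$ are completely reducible and
there are finitely many simple ones.

For a Lie algebra $\dg$ this property holds at all admissible levels; this
was conjectured in~\cite{AM} and proved by Arakawa~\cite{A}. Gorelik and
Serganova~\cite{GS} introduced snowflake modules and used them to extend
Arakawa's Theorem to $\osp(1|2n)$. In the presence of isotropic roots
admissibility does not imply rationality, see~\cite{GS2},~\cite{LW1}. The
strongest results in this case are due to Gorelik and Kac~\cite{GK2}. For
$\dg\ne D(2|1;a)$ they classify the levels which are admissible in their
sense, reduce the description of $V_k(\fg)$-modules to the largest even
subalgebra, and prove rationality at the boundary admissible levels. (The last
statement was conjectured in~\cite{LW1}; it is recalled in~\cite{LW2}.)
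We give the complete answer.

\subsection{}\label{main}
In (b)--(e) below we write $k+h^\vee=p/u$, where $p\ne0$ and $u>0$ are coprime
integers. For $\fsl(m|n)$ and $\osp(m|2n)$ the form is normalized by
$(\ve_i|\ve_i)=1=-(\delta_j|\delta_j)$. For $F(4)$ and $G(3)$ the long roots
of $\fso_7$ and $G_2$ have square length $2$.

\begin{thm}
Let $k\ne-h^\vee$. The $V_k(\fg)$-modules in $\CO$ are completely reducible
if and only if one of the following holds.
\begin{enumerate}
\item[(a)] $\dg$ is a Lie algebra or $\osp(1|2n)$, and $k$ is admissible.
\item[(b)] $\dg=\fsl(m|n)$, $m>n\ge1$, and $p=h^\vee=m-n$.
\item[(c)] $\dg=\osp(m|2n)$, $m\ge2$, $n\ge1$, so that $h^\vee=m-2n-2$, and
$$p=h^\vee,\ u\text{ is odd};\quad\text{or}\quad p=h^\vee+1;\quad\text{or}\quad
p=h^\vee+2,\ u\text{ is even}.$$
\item[(d)] $\dg=F(4)$, and $p\in\{3,4\}$ for odd $u$, $p\in\{3,5\}$ for even $u$.
\item[(e)] $\dg=G(3)$, and $p\in\{2,3\}$ if $3\nmid u$, $p\in\{2,4,5\}$ if $3\mid u$.
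\item[(f)] $\dg=D(2|1;a)$, one of the three copies of $\fsl_2^{(1)}$ in $\fg$ has level
$1/u$ with $u\in\ZZ_{>0}$, and another one has a positive rational level.
\end{enumerate}
In all these cases $V_k(\fg)$ is rational in $\CO$.
\end{thm}

Rationality in (a) is the content of~\cite{A},~\cite{GS}. The boundary levels
of~\cite{GK2} are those in (b), and those in (c)--(e) with $p=h^\vee$ and $u$
prime to the lacety of the largest even subalgebra. To our knowledge, the
remaining series and the ``only if'' part (even for Lie algebras) were not
known, apart from special cases such as those in~\cite{GS2},~\cite{LW1}.

\subsection{}\label{main2}
The proof requires Arakawa's Theorem in a form which covers more levels than
those of~\cite{GK2}. For a simple ideal $\fa$ of $\dg_{\ol0}$ with the highest root
$\theta$ we set
$$k_\fa:=2k/(\theta|\theta),\qquad \kappa_\fa:=2(k+h^\vee)/(\theta|\theta).$$
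We call $\fa$ {\em positive} if $\kappa_\fa\in\QQ_{>0}$. We call $k$
{\em admissible} if a positive ideal exists and each positive ideal generates
in $V_k(\fg)$ a simple affine vertex algebra of admissible level.
Proposition~\ref{admlevel} turns this condition into an explicit inequality.

\begin{thm}
If $k$ is admissible, then the maximal ideal of $V^k(\fg)$ is generated by the
maximal ideals of the subalgebras $V^{k_\fa}(\fa^{(1)})$, where $\fa$ runs
through the positive ideals.
\end{thm}

The classification of simple $V_k(\fg)$-modules in $\CO$ follows, see
Corollary~\ref{arakawa}. Such a reduction to an even subalgebra appears
in~\cite{GS2} for integrable levels and in~\cite{GS} for $\osp(1|2n)$; for the
levels listed in~\cite{GK2} it should be attributed to that paper. Our theorem
includes, in addition, the algebras $D(2|1;a)$, the levels at which the smaller
ideal is positive, and the subprincipal levels for $F(4)$, $G(3)$ and all
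$\osp(m|2n)$. We do not treat the critical level, and we do not classify the
simple modules at non-admissible levels.

As in~\cite{GS}, the main tool is the Enright functor. Together with odd
reflections it moves a simple module through all chambers of its integral
alcove. The highest weights which appear in this way form a concave piecewise
affine function (Section~\ref{secE}). In Section~\ref{secB} we maximize the
difference between this function and a quadratic form and obtain a
``balanced'' weight. The classical argument with the Casimir operator, applied
to this weight instead of the highest weight, gives Theorem~\ref{main2}
(Section~\ref{secA}). In Section~\ref{secR} we show that rationality is governed
by the number of isotropic roots orthogonal to the balanced weight.

\section{Roots and chambers}
\subsection{Notations}\label{notat}
We follow the terminology of~\cite{GS} and refer to the numbering of its arXiv
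version. The categories $\CO^{fin}\subset\CO\subset\CO^{inf}$ are those
of~\cite[1.11]{GS}. One has $\fg=\dg[t,t^{-1}]\oplus\CC K\oplus\CC d$. For
$\dg=\psl(n|n)$ we replace $\fg$ by the Kac--Moody superalgebra of type
$A(n-1|n-1)^{(1)}$, see~\cite[1.7]{GS}; then $\dot\fh$ is the Cartan subalgebra of
$\fgl(n|n)$, and the identity matrix acts by zero on all our modules.

We set $\kappa:=k+h^\vee\neq 0$ and denote by $I(k)$ the maximal ideal of
$V^k(\fg)$. A $V_k(\fg)$-module is a restricted $\fg$-module of level $k$ on
which the fields from $I(k)$ vanish. We ignore parity change, and we count
simple modules up to adding a constant to $d$.

A weight is written as $\nu=\nu(K)\Lambda_0+\dot\nu+\nu(d)\delta$. By a root we
mean a real root $\gamma=\dot\gamma+j\delta$, $\dot\gamma\in\dot\Delta$; the set of these
roots is $\Delta$. We put $\pr\nu\alpha:=2(\nu|\alpha)/(\alpha|\alpha)$. Recall
that if isotropic roots $\beta,\beta'$ are not orthogonal, then one of
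$\beta\pm\beta'$ is an even root.

Let $E:=\RR\dot\Delta$ (for $\psl(n|n)$ take the real span of all
$\ve_i,\delta_j$). This space is the orthogonal sum of the spans $E_\fa$ of the
roots of the simple ideals $\fa\subset\dg_{\ol0}$ and of at most two lines. On each
summand the form
$$b:=\Ree\bigl(\kappa^{-1}(-|-)\bigr)$$
is a real multiple of a Euclidean form. Let $E^+$ be the sum of the summands on
which $b$ is positive, and let $E^-$ be the sum of the others. We write
$\xi=\xi^++\xi^-$ and $|\xi^\pm|^2:=\pm b(\xi^\pm,\xi^\pm)$. A positive ideal $\fa$ has
$E_\fa\subset E^+$.

The elements $x=x^++x^-$ of $E^*\subset\dot\fh$ are called points, and $(E^+)^*$ is identified
with $E^+$ by means of $b$. A weight defines the affine function
$\nu(x):=\nu(d)+\dot\nu(x)$. If $\nu(K)=\kappa$ and $\dot\nu^+,\dot\alpha\in E^+$, then
\begin{equation}\label{eqpoint}
\alpha(\dot\nu^+)=\tfrac12|\dot\alpha|^2\pr\nu\alpha ,
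\end{equation}
provided that $\pr\nu\alpha$ is real.

\subsection{The vector $\rho_*$}\label{rhostar}
We fix $\dot\Delta^+_{\ol0}$ and consider only the bases $\dot\Sigma$ of
$\dot\Delta$ which are compatible with it. For a dominant point $x$ set
$$F(x):=\frac12\sum_{\alpha\in\dot\Delta^+_{\ol0}}\alpha(x)
-\frac14\sum_{\beta\in\dot\Delta_{\ol1}}|\beta(x)|.$$
The Weyl vector $\dot\rho$ of any base satisfies $\dot\rho(x)\ge F(x)$. Equality
holds if the base is {\em adapted} to $x$, i.e., non-negative on $x$.

\begin{lem}
There exists $\rho_*\in E$ such that $(\rho_*|\rho_*)=(\dot\rho|\dot\rho)$ and
$F(x)\le\rho_*(x)$ for all dominant $x$. If $\rho_*\ne0$, then $\rho_*$ is a dominant
vector in $E_\fb$ for one simple ideal $\fb$, and $F(y_*)=\rho_*(y_*)$, where
$y_*\in E_\fb^*$ corresponds to $\rho_*$ under an invariant Euclidean form.
\end{lem}
\begin{proof}
We list a base and a vector $\rho_*=\dot\rho+\frac12\sum\beta_i$, where the $\beta_i$ form a
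(possibly empty) set of pairwise orthogonal isotropic simple roots. The base is
adapted to $y_*$ and $\beta_i(y_*)=0$. Since the odd reflection in $\beta_i$ replaces
$\dot\rho$ by $\dot\rho+\beta_i$, this implies the claims.

If there are no isotropic roots, take $\rho_*=\dot\rho$.

For $\fsl(m|n)$ or $\psl(n|n)$ with $N:=m-n\ge0$ take the base given by the word
$\ve^{\lfloor N/2\rfloor}(\ve\delta)^n\ve^{\lceil N/2\rceil}$. Then $\rho_*$ is the
Weyl vector of $\fsl_N$, placed in the unpaired coordinates.

For $\osp(m|2n)$ set $N:=m-2n$ and take the word which ends with
$\min(\lfloor m/2\rfloor,n)$ pairs $\delta\ve$. Then
$\rho_*=\sum_i\max(\frac N2-i,0)\ve_i$ for $N\ge0$ and
$\rho_*=\sum_i\max(1-\frac N2-i,0)\delta_i$ for $N<0$.

For $D(2|1;a)$ take three odd simple roots; then $\rho_*=\dot\rho=0$. For $F(4)$
take $\ve_2-\ve_3$ and three odd roots orthogonal to $\ve_1+\ve_2$; then
$\rho_*=\dot\rho=\ve_1+\ve_2$. For $G(3)$ take
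$\{\delta_1,\alpha_s-\delta_1,\alpha_l\}$, where $\alpha_s,\alpha_l$ are the short and the
long simple roots of $G_2$; then $\rho_*=\dot\rho+\frac12(\alpha_s-\delta_1)$ is half
of the highest root of $G_2$.
\end{proof}

\subsection{Chambers}\label{chambers}
The zero sets of roots are called walls, and they divide $E^*$ into chambers. A
chamber $C$ {\em touches} $x$ if $x\in\ol C$. The facets of $C$ determine a base
$\Sigma_C$ of $\fg$. Passing to the adjacent chamber $C'$ through the wall of
$\gamma\in\Sigma_C$ is the reflection of the base in $\gamma$, which is an odd reflection
if $\gamma$ is isotropic. The Weyl vectors are related by $\rho_{C'}=\rho_C+\gamma$
for isotropic $\gamma$, and by $\rho_{C'}=\rho_C-\gamma$ otherwise. We denote by
$M_C[\nu]$ and $L_C[\nu]$ the Verma module and the simple module with the highest
weight $\nu-\rho_C$ for the base $\Sigma_C$.

The dominant chambers which touch $0$ are called {\em standard}. They correspond
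to the bases $\dot\Sigma$, and for them $\rho_C=h^\vee\Lambda_0+\dot\rho$. The category
$\CO$ is defined by a fixed standard chamber $C_0$.

Let $L=L(\lambda)$. An even root $\alpha$ is {\em integral} if
$\pr\lambda\alpha\in\ZZ$; for $\alpha/2\notin\Delta$ this is equivalent to
$\pr{\lambda+\rho_C}\alpha\in\ZZ$. The integral roots form a root system
$\Delta(L)$ with the base $\Pi(L)$. Its part in $\fa^{(1)}$ is denoted by
$\Delta_\fa(L)$ or $\Delta_\fa(\lambda)$. The {\em alcove} of $L$ is
$$A=A^+\times A^-:=\{x\in E^*\,|\ \alpha(x)>0\text{ for all }\alpha\in\Pi(L)\}.$$
It contains all standard chambers. Below all chambers are taken inside $A$.

\section{Enright functor and snowflake modules}\label{secE}
\subsection{Enright functor}\label{enright}
Let $\alpha$ be an even root and let $e,h,f$ be the standard basis of $\fsl_2(\alpha)$.
The twisted localization~\cite{M} of a module $M$ is
$\cD_a(M)=\bigcup_i f^{a-i}\otimes M$, and the Enright functor $\cC_a$ takes $M$ to the
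$e$-locally finite part of $\cD_a(M)$. We use the following results
of~\cite[2.2.2, 2.2.5, 3.1, 3.2]{GS}. The functor $\cC_a$ commutes with restriction
to subalgebras containing $\fsl_2(\alpha)$. For $a\notin\ZZ$ it is an equivalence between the
categories of $e$-locally finite, $h$-diagonalizable modules with eigenvalues in $a+\ZZ$
and in $-a+\ZZ$. If, in addition, $\alpha$ or $\alpha/2$ is simple, then it preserves
$\CO^{fin}$ and takes $M(\lambda),L(\lambda)$ to $M(r_\alpha.\lambda),L(r_\alpha.\lambda)$.
Let $r^{ad}_\alpha:=\exp(\ad e)\exp(-\ad f)\exp(\ad e)$. The next lemma is standard.

\begin{lem}
If $M$ is a $V_k(\fg)$-module, then so are $\cD_a(M)$ and the twist of $M$ by $r^{ad}_\alpha$.
\end{lem}
\begin{proof}
Let $J$ be the span of the modes of all fields from $I(k)$. By the commutator
formula $\ad e$ and $\ad f$ preserve $J$. They act on it locally nilpotently, since
they shift the $\dot\fh$-weight of a field and do not raise its conformal weight. Hence
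$r^{ad}_\alpha J=J$. The formula
$$X(f^c\otimes v)=\sum_i(-1)^i\binom ci f^{c-i}\otimes(\ad f)^i(X)v,$$
applied to $X\in\fg$, shows that $\cD_a(M)$ is restricted. Applied to $X\in J$, it shows
that $J$ annihilates $\cD_a(M)$.
\end{proof}

\subsection{Transport}\label{transport}
Let $C,C'\subset A$ be adjacent along the wall of $\gamma\in\Sigma_C$. We define an
equivalence from $\CO^{fin}$ for $\Sigma_C$ to $\CO^{fin}$ for $\Sigma_{C'}$, on the modules with
weights in $\lambda+\ZZ\Delta$. If $\gamma$ is isotropic, it is the identity, see~\cite[1.11.2]{GS}.
Otherwise the even root $\alpha\in\{\gamma,2\gamma\}$ is not integral, and we take the Enright
functor followed by the twist by $r^{ad}_\alpha$. We call these functors
{\em transports}. They preserve $V_k(\fg)$-modules.

A non-isotropic transport takes $M_C[\nu],L_C[\nu]$ to $M_{C'}[\nu],L_{C'}[\nu]$. Hence,
starting from $L=L_{C_0}[\lambda+\rho]$, we obtain modules $L_C=L_C[\nu_C]$, where
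\begin{equation}\label{rule}
\nu_{C'}=\begin{cases}\nu_C+\gamma&\text{if $\gamma$ is isotropic and }(\nu_C|\gamma)=0,\\
\nu_C&\text{otherwise.}\end{cases}
\end{equation}
All $\nu_C$ have the same square length. For $x\in\ol C$ we set
$\phi_L(x):=\Ree\nu_C(x)$.

\begin{lem}
(i) The weight $\nu_C$ does not depend on the path from $C_0$ to $C$ in $A$.

(ii) If $L_C$ is a subquotient of $M_C[\nu]$ for one chamber $C$, then this holds for
all $C\subset A$, and $\phi_L\le\Ree\nu$ on $\ol A$.

(iii) One has $\phi_L=\min_C\Ree\nu_C$ on $\ol A$.
\end{lem}
\begin{proof}
For an isotropic $\gamma$ the modules $M_C[\nu]$ and $M_{C'}[\nu]$ are induced from
two-dimensional modules over the same parabolic subalgebra, and these have the same composition
factors. So each transport preserves the property of being a subquotient of the
Verma module labelled by $\nu$. If a closed path takes $\nu_C$ to $\nu'$, it follows that
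$\nu_C-\nu'\in\ZZ_{\ge0}\Sigma_C$. The reverse path gives the opposite inclusion, which proves~(i).
In (ii) one has $\nu-\nu_C\in\ZZ_{\ge0}\Sigma_C$, and this function is non-negative on $\ol C$.
Taking $\nu=\nu_{C'}$ we get~(iii).
\end{proof}

\subsection{Snowflake modules}\label{snow}
\begin{defn}
The module $L$ is {\em dominant at} $\alpha\in\Pi(L)$ if $\pr{\nu_C}\alpha>0$ for
some $C\subset A$. It is {\em $\fa$-snowflake} if it is dominant at all
$\alpha\in\Pi(L)\cap\Delta_\fa(L)$.
\end{defn}

\subsubsection{}\label{segment}
Take $\alpha\in\Pi(L)$ and a generic point $z\in C$, and set
$y:=z-\frac12\alpha(z)\dot\alpha^\vee$. Then $\alpha(y)=0$, and $\alpha'(y)>0$ for all other
$\alpha'\in\Pi(L)$. The segment from $y$ to $z$ starts in a chamber with a facet on the wall of
$\alpha$, stays in $A$ and crosses one wall at a time. If a root $\beta$ turns from positive to negative on
this segment, then $\pr\beta\alpha<0$. By~\eqref{rule} the number $\pr{\nu_{C'}}\alpha$ does not
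increase as $C'$ moves from $y$ to $z$.

\subsubsection{}\label{criterion}
Criteria of the following kind are given in~\cite[4.6]{GS} and~\cite{GK2}.

\begin{prop}
For $\alpha\in\Pi(L)\cap\Delta_\fa(L)$ the following conditions are equivalent:

(a) $L$ is dominant at $\alpha$;

(b) $\pr{\nu_C}\alpha>0$ for every chamber $C$ with a facet on the wall of $\alpha$;

(c) $\pr{\eta+\rho_\fa}\alpha>0$ for every simple $\fa^{(1)}$-subquotient $L_\fa(\eta)$ of $L$.
\end{prop}
\begin{proof}
Consider the set of shifted highest weights of the simple $\fa^{(1)}$-subquotients of
$L_C$, modulo $\CC\delta$. It does not depend on $C$. For the walls of $\fa^{(1)}$ this holds because the Enright
functor commutes with restriction. For an isotropic wall the module does not change. For
any other wall $\fsl_2$ commutes with $\fa[t,t^{-1}]$, so over this algebra each of $L_C,L_{C'}$
embeds in an increasing union of copies of the other.

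Let $C$ have a facet on the wall of $\alpha$. Then $\alpha$ or $\alpha/2$ lies in $\Sigma_C$, and
$\alpha$ is simple for $\fa^{(1)}$. So the inequality $\pr{\nu_C}\alpha>0$ and condition (c)
are both equivalent to the local nilpotency of $\fg_{-\alpha}$ on $L_C$. Thus (b) and (c)
are equivalent to this inequality for a single such $C$. By~\ref{segment} the latter is
equivalent to (a).
\end{proof}

\subsubsection{}\label{restr}
Let $\ft$ be a non-twisted affine Lie algebra. We use two known results.

{\em A $\ft$-module in $\CO^{inf}$ is completely reducible if all its simple subquotients
$L(\eta)$ have infinite $\Delta(\eta)$ and are snowflake, i.e.,
$\pr{\eta+\rho}\alpha>0$ for $\alpha\in\Pi(\eta)$} (\cite{KW};
\cite[4.2, 4.4, 4.6.3, 4.8.1]{GS}).

{\em For an admissible level $\ell$ a module $L(\eta)$ of this level is a
$V_\ell(\ft)$-module if and only if it is snowflake and
$\Delta(\eta)\cong\Delta(\ell\Lambda_0)$} (\cite{A}). Here $\cong$ means
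conjugacy under the extended affine Weyl group, see~\cite[5.1.7]{GS}.

A module in $\CO$ restricts to a module in $\CO^{inf}(\fa^{(1)})$, and each of its simple
$\fa^{(1)}$-subquotients occurs in a simple $\fg$-subquotient. Hence
Proposition~\ref{criterion} gives the following.

\begin{cor}
A positive ideal $\fa$ generates in $V_k(\fg)$ a simple vertex algebra of admissible level
if and only if $L(k\Lambda_0)$ is $\fa$-snowflake. In this case a module of level $k$ in $\CO$ is a
$V_{k_\fa}(\fa^{(1)})$-module if and only if each of its simple subquotients $L$ is
$\fa$-snowflake and has $\Delta_\fa(L)\cong\Delta_\fa(k\Lambda_0)$.
\end{cor}

\subsection{Admissible levels}\label{table}
Let $\fa$ be a positive ideal with the lacety $r^\vee$, the highest root $\theta$ and the
highest short root $\theta_s$. Let $u_\fa$ be the denominator of $k_\fa$ and put
$p_\fa:=u_\fa\kappa_\fa$. Set $(\vt,j_0):=(\theta,u_\fa)$ if $u_\fa$ is prime to $r^\vee$
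(the principal case), and $(\vt,j_0):=(\theta_s,u_\fa/r^\vee)$ otherwise (the subprincipal
case). The base of $\Delta_\fa(k\Lambda_0)$ consists of the simple roots of $\fa$ and
$$\alpha'_0:=j_0\delta-\vt,\qquad\text{and}\qquad
\pr{\kappa\Lambda_0+\xi}{\alpha_0'}=p_\fa-\xi(\vt^\vee)\ \text{ for }\xi\in E.$$

The following table is computed from the definition of $F$; its last column is explained
in~\ref{family}. Here $\kappa=p/u$, the number $N$ is as in~\ref{rhostar} (but may be negative
for $\fsl(m|n)$), and $\fso_4$ stands for either of its two ideals.
{\small
$$\begin{array}{l|l|c|c|c}
\fa\subset\dg&\text{case}&p_\fa&F(\vt^\vee)&F_\fl(\vt^\vee)\\ \hline
\fsl_m\subset\fsl(m|n)&&p&N-1&N\\
\fso_m\subset\osp(m|2n)&m\ge4;\ m\text{ even or }u\text{ odd}&p&N-3&N-1\\
&m\text{ odd},\ u\text{ even}&p&N-2&N\\
&m=3,\ u\text{ odd}&2p&N-2&N\\
\fsp_{2n}\subset\osp(m|2n)&p-uN\text{ even}&-p/2&-N/2&1-N/2\\
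&p-uN\text{ odd},\ n\ge2&-p&-N-1&1-N\\
&p-uN\text{ odd},\ n=1&-p&-N/2&1-N/2\\
\fso_7\subset F(4)&u\text{ odd}&p&2&4\\
&u\text{ even}&p&1&5\\
G_2\subset G(3)&3\nmid u&p&1&3\\
&3\mid u&p&1&5\\
\fsl_2\subset D(2|1;a)&&u_\fa k_\fa&-1&1
\end{array}$$}

\subsubsection{}\label{lattice}
\begin{lem}
Let $\rho_*\ne0$, and let an isotropic root $\dot\beta+j\delta$ be orthogonal to a weight in
$\kappa\Lambda_0+\dot\rho+\ZZ\Delta$. If $\kappa_\fb\notin\QQ$, then $j=0$. If $\fb$ is positive,
then $j\in j_0\ZZ$ and $|\dot\beta(y_*)|\le\vt(y_*)$.
\end{lem}
\begin{proof}
The algebras in question are $\fsl(m|n)$ with $|N|\ge2$, $\osp(m|2n)$ with $m\ge2$ and
$N\notin\{0,1,2\}$, $F(4)$ and $G(3)$. For each of them one checks that
$(\dot\rho+\ZZ\dot\Delta\,|\,\dot\beta)\subset\frac12(\theta_s|\theta_s)\ZZ$,
$r^\vee(\kappa_\fb-k_\fb)\in\ZZ$ and $|\dot\beta(y_*)|\le\theta_s(y_*)\le\theta(y_*)$.
The first inclusion gives $jr^\vee\kappa_\fb\in\ZZ$, so $jr^\vee k_\fb\in\ZZ$, and the claims follow.
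\end{proof}

\subsubsection{}\label{admlevel}
\begin{prop}
For a positive ideal $\fa$ the following conditions are equivalent:
$L(k\Lambda_0)$ is $\fa$-snowflake; $\ p_\fa>F(\vt^\vee)$; $\ p_\fa>\rho_*(\vt^\vee)$.
\end{prop}
\begin{proof}
If $\rho_*=0$ or $\fa\ne\fb$, then $F(\vt^\vee)\le\rho_*(\vt^\vee)=0$ and both inequalities hold. For
$\fa=\fb$ one has $F(\vt^\vee)=\rho_*(\vt^\vee)$ with four exceptions. For $\osp(m|2n)$ with $N=3$
(principal) or $N=-1$ (subprincipal) these numbers are $0,\frac12$. In the subprincipal case
they are $1,\frac32$ for $G(3)$ and $1,2$ for $F(4)$. In all four cases $p_\fa$ is an integer, and in the
last one it is odd. So the two inequalities are equivalent.

The module $L(k\Lambda_0)$ is locally finite over $\dg$, so it is dominant at the simple roots of
$\fa$. For a standard chamber $\nu_C=\kappa\Lambda_0+\dot\rho$. Taking a base adapted to
$\vt^\vee$, we see that $p_\fa>F(\vt^\vee)$ implies dominance at $\alpha_0'$.

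Now let $p_\fa\le F(\vt^\vee)$, so that $\fa=\fb$. Take a generic dominant point $y$ on the wall of
$\alpha'_0$, close to $\frac12j_0\vt^\vee$, and the base adapted to $y$. By
Proposition~\ref{criterion} it is enough to show that $\nu_C=\kappa\Lambda_0+\dot\rho$ along the whole
segment from $0$ to $y$. Otherwise an isotropic root $\beta=\dot\beta+j\delta$ with $j>0$ changes its sign on this
segment and is orthogonal to $\kappa\Lambda_0+\dot\rho$. By Lemma~\ref{lattice} one has $j\ge j_0$,
so $|\dot\beta(\vt^\vee)|\ge2$. This happens only in the subprincipal case for $\fb=\fso_{2r+1}$ or
$G_2$, and then $\beta=\alpha'_0-\delta_i$. For $\fso_{2r+1}$ one has $(\dot\rho|\dot\beta)\in\ZZ$ and
$j_0\kappa=p/2\notin\ZZ$. For $G_2$ the base is the one in~\ref{rhostar}, and
$(\dot\rho|\dot\beta)=0\ne j_0\kappa$. In both cases we get a contradiction.
\end{proof}

\section{Balanced weights}\label{secB}
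Let $L$ be a simple module of level $k$ in $\CO$ and let
$\Pi^+:=\{\alpha\in\Pi(L)\,|\,\dot\alpha\in E^+\}$. In this section we assume that
$\dot\nu_C^+\in E^+$ and that $L$ is dominant at all $\alpha\in\Pi^+$. We fix a point
$x^-\in A^-$ at which no non-isotropic root with $\dot\gamma\in E^-$ vanishes, and we consider the points
$x=x^++x^-\in\ol A$. Let $\Delta_x$ be the set of roots vanishing at $x$. All non-isotropic roots in
$\Delta_x$ have positive $b$-norm.

\subsection{}\label{local}
\begin{lem}
Let $\beta,\beta'\in\Delta_x$ be isotropic.

(i) If $\gamma\in\Delta_x$ is even and $(\beta|\gamma)\ne0$, then $\pr\beta\gamma=\pm1$ and
$\gamma/2\notin\Delta$.

(ii) If $(\beta|\beta')\ne0$, then one of $\beta\pm\beta'$ has positive $b$-norm, and this one is an
even root. It is integral if $\beta,\beta'$ are orthogonal to some $\nu_C$.

(iii) Let $x\in A$ and let $C$ touch $x$. The isotropic roots in $\Delta_x$ which are positive on $C$
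and orthogonal to $\nu_C$ form a linearly independent set $S$ of pairwise orthogonal roots. The
weights of the chambers touching $x$ are exactly $\nu_C+\sum_{\beta\in S'}\beta$ with $S'\subset S$.
\end{lem}
\begin{proof}
A pair of roots violating (i) exists only for $\osp(2r+1|2n)$ and $G(3)$. For such a pair
$\beta-\frac12\pr\beta\gamma\gamma$ is a root of negative $b$-norm, which cannot lie in
$\Delta_x$. In (ii) one of $\beta\pm\beta'$ is an even root in $\Delta_x$, so its $b$-norm
$\pm2b(\beta,\beta')$ is positive. By (i) its half is not a root, so it is integral if it is orthogonal to
$\nu_C$.

In (iii) the set $\Delta_x$ contains no integral roots, so the roots in $S$ are pairwise orthogonal by~(ii).
Non-proportional orthogonal isotropic roots in $\Delta_x$ are linearly independent. For $\beta\in S$ the set $\pm S$ is
orthogonal to $\nu_C+\beta$, so by symmetry it is the same for all chambers touching $x$.
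It remains to use~\eqref{rule}.
\end{proof}

\subsection{}\label{boundary}
\begin{lem}
Let $\alpha\in\Pi^+$ vanish at $x$ and let $C$ touch $x$. Then $\pr{\nu_C}\alpha\ge0$. In the case of equality there
is an isotropic $\beta\in\Delta_x$ with $(\nu_C|\beta)=0$ and $(\beta|\alpha)\ne0$.
\end{lem}
\begin{proof}
Take $z\in C$ close to $x$ and the segment $y+s\dot\alpha^\vee$ from~\ref{segment}. It crosses only walls
passing through $x$. By Proposition~\ref{criterion} the value $\pr\nu\alpha$ is positive at the start. By
Lemma~\ref{local}~(i), if the weight changes at all, then this value is an integer and each change lowers it by $1$. If
the final value is $0$, the last change provides $\beta$.

Suppose that the final value is negative. Then there are two consecutive changes, caused by roots $\beta_0$ and
$\beta$, such that the weight $\nu$ between them is orthogonal to $\alpha,\beta_0,\beta$. On the segment
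$$\beta_0=s_0-s,\qquad \beta=s_1-s,\qquad r_\alpha\beta_0=\beta_0+\alpha=s_0+s,\qquad 0<s_0<s_1 .$$
If $b(\beta,\beta_0)>0$, then $\beta+\beta_0$ is an integral root by Lemma~\ref{local}~(ii). Otherwise
$b(\beta,r_\alpha\beta_0)=b(\beta,\beta_0)+b(\beta,\alpha)<0$, and $\beta-r_\alpha\beta_0$ is an integral root.
These roots vanish at $s=(s_1+s_0)/2$ and at $s=(s_1-s_0)/2$ respectively. Both points lie in $A$, a contradiction.
\end{proof}

\subsection{}\label{balanced}
\begin{prop}
There exist a point $x=x^++x^-\in\ol A$, a weight $\nu$, a linearly independent set $S\subset\Delta_x$ of
isotropic roots which are orthogonal to each other and to $\nu$, and numbers $0<t_\beta<1$ such that

(a) for each $S'\subset S$ the weight $\nu+\sum_{\beta\in S'}\beta$ is $\nu_C$ for some $C$ touching $x$;

(b) the weight $\mu:=\nu+\sum_{\beta\in S}t_\beta\beta$ satisfies $\dot\mu^+=x^+$.
\end{prop}
We call $\mu$ a {\em balanced weight}. It is a convex combination of the weights in~(a), so
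\begin{equation}\label{eqbal}
(\mu|\mu)=(\nu|\nu),\qquad \phi_L(x)=\Ree\mu(x),\qquad \phi_L\le\Ree\mu\ \text{ on }\ol A.
\end{equation}
In particular, $x^+$ is the point of maximum of $\phi_L(x^++x^-)-\frac12|x^+|^2$ on $\ol{A^+}$.

\begin{proof}
Fix $x_0\in A^+$. For $0<\epsilon<1$ let $x^+$ maximize the concave function
$$(1-\epsilon)\,\phi_L(x^++x^-)+\epsilon\, b(x_0,x^+)-\tfrac12|x^+|^2$$
on $\ol{A^+}$. Since $\phi_L$ is bounded above by an affine function, these points exist and stay bounded as
$\epsilon\to0$. Let $\Pi_x:=\Pi^+\cap\Delta_x$. Near $x$ the function $\phi_L$ is the minimum of $\Ree\nu_C$ over
the chambers touching $x$. The Lagrange conditions give a convex combination $\mu$ of these $\nu_C$ and
$c_\alpha\ge0$ such that
$$w:=(1-\epsilon)\dot\mu^++\epsilon x_0=x^+-\sum_{\alpha\in\Pi_x}c_\alpha\dot\alpha .$$
By Lemma~\ref{boundary} and~\eqref{eqpoint} one has $\alpha(w)>0$ for $\alpha\in\Pi_x$. Therefore
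$|w-x^+|^2=-\sum c_\alpha\alpha(w)\le0$. Hence $w=x^+$, so $\Pi_x$ is empty and $x\in A$. By
Lemma~\ref{local}~(iii) we have $\mu=\nu+\sum_{\beta\in S} t_\beta\beta$ with $0\le t_\beta\le1$, and (a) holds.

A bounded set meets finitely many chambers. So there is a sequence $\epsilon\to0$ along which $\nu,S$ are constant and
$x^+,t_\beta$ converge. The limit satisfies (a) and (b). Finally, remove from $S$ the roots with
$t_\beta\in\{0,1\}$, adding to $\nu$ those with $t_\beta=1$.
\end{proof}

\section{Arakawa's Theorem for admissible levels}\label{secA}
\subsection{}\label{ideal}
The next statement contains Theorem~\ref{main2}. If there are no positive ideals, it says that $V^k(\fg)$ is simple;
this is known from~\cite{GK1},~\cite{HR}.

\begin{thm}
Assume that $L(k\Lambda_0)$ is $\fa$-snowflake for every positive ideal $\fa$. Then $I(k)$ is generated by the
maximal ideals of the subalgebras $V^{k_\fa}(\fa^{(1)})$ with positive $\fa$.
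\end{thm}
\begin{proof}
Let $I'$ be the ideal which they generate. By Corollary~\ref{restr} one has $I'\subset I(k)$. Suppose that
$I'\ne I(k)$ and let $L$ be a simple subquotient of $I(k)/I'$. The eigenvalues of $d$ on $I(k)$ are negative, so
$\phi_L(0)<0$.

By Corollary~\ref{restr} the module $L$ is $\fa$-snowflake for positive $\fa$. If $E_\fa\subset E^+$ and
$\fa$ is not positive, then $\kappa_\fa\notin\QQ$ and $\Delta_\fa(L)$ is the root system of $\fa$. In this case $L$ is
$\fa$-snowflake because it is locally finite over $\dg$. Thus Section~\ref{secB} applies to $L$.
For each standard chamber $C$ the module $L$ is a subquotient of $M_C[\kappa\Lambda_0+\dot\rho]$.
By Lemmas~\ref{transport} and~\ref{rhostar},
\begin{equation}\label{upper}
\phi_L\le F\le\rho_*\ \text{ on }\ol A,\qquad(\nu_C|\nu_C)=(\rho_*|\rho_*).
\end{equation}

Apply Proposition~\ref{balanced} to small regular dominant points $x^-$ and let $x^-\to0$. The points $x^+$
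stay bounded, by their description as points of maximum. Passing to a subsequence, we obtain a point
$x\in\ol{A^+}$ and a weight $\mu$ with
$$\dot\mu^+=x,\qquad(\mu|\mu)=(\rho_*|\rho_*),\qquad\phi_L(x)=\mu(x).$$
Here $\mu$ is a convex combination of weights $\nu_C$, where $C$ touches $x$ and lies in the fundamental alcove
of $\fa^{(1)}$ for each $\fa$ with $E_\fa\subset E^-$.

{\em Step 1: $|\dot\mu^-|\ge|\rho_*^-|$.} We may assume that $|\rho_*^-|\ne0$. Then $E_\fb\subset E^-$, and we
normalize $y_*$ by $\xi(y_*)=-b(\xi,\rho_*)$. Let $C$ be one of the above chambers. It can be reached from $C_0$
without crossing the walls of $\fb^{(1)}$. So $L_C$ is locally finite over $\fb$, and
$\dot\nu_C(y_*)\ge\dot\rho_C(y_*)$. For $\beta\in\dot\Delta_{\ol1}$ let $m(\beta)$ be the least $j$ such that
$\beta+j\delta$ is positive on $C$. Then
$$\dot\rho_C(y_*)=\frac12\sum_{\alpha\in\dot\Delta_{\ol0}^+}\alpha(y_*)
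+\frac12\sum_{\beta\in\dot\Delta_{\ol1}}m(\beta)\beta(y_*),$$
since this holds for $C_0$ and both sides change equally at each crossing. As $C$ touches $x$, the number
$m(\beta)$ differs by at most $\frac12$ from a number $\ol m(\beta)$ which depends only on $\beta(x)$. The Weyl group of
$\fb$ fixes $x$. Hence it fixes $\sum\ol m(\beta)\beta$, and this vector vanishes on $y_*$. We conclude that
$\dot\nu_C(y_*)\ge F(y_*)=|\rho_*|^2$. Thus $-b(\dot\mu^-,\rho_*)\ge|\rho_*|^2$, and the claim follows from the
Cauchy--Schwarz inequality.

{\em Step 2: $x=\rho_*^+$ and $\phi_L(x)=\rho_*(x)$.} Dividing the equality $(\mu|\mu)=(\rho_*|\rho_*)$ by $\kappa$ and
taking the real part, we get
$$2\mu(d)=|\rho_*^+|^2-|\rho_*^-|^2-|x|^2+|\dot\mu^-|^2.$$
Since $\phi_L(x)=\mu(d)+|x|^2$, this gives
$$2\bigl(\phi_L(x)-\rho_*(x)\bigr)=|x-\rho_*^+|^2+\bigl(|\dot\mu^-|^2-|\rho_*^-|^2\bigr).$$
The left-hand side is non-positive by~\eqref{upper}. By Step~1 all terms vanish.

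{\em Step 3.} If $\rho_*^+=0$, we get $\phi_L(0)=0$, a contradiction. So $x=\rho_*\ne0$ is a positive multiple of $y_*$. If $\fb$ is
positive, then $\vt(x)<j_0$ by Proposition~\ref{admlevel} and~\eqref{eqpoint}; otherwise $\kappa_\fb\notin\QQ$.
In both cases there is $t_0>1$ such that the segment $[0,t_0x]$ lies in $\ol A$ and, by Lemma~\ref{lattice},
each isotropic root which vanishes somewhere on this segment and is orthogonal to some $\nu_C$ has $j=0$.
By~\eqref{rule} all chambers touching the segment have the same value $\nu_C(d)=\phi_L(0)$. So the continuous function
$(\phi_L(tx)-\phi_L(0))/t$ takes finitely many values on $(0,t_0]$ and is constant. Therefore
$\phi_L(tx)-\rho_*(tx)$ is affine in $t$. It is negative at $t=0$ and zero at $t=1$, so it is positive at $t_0$.
This contradicts~\eqref{upper}.
\end{proof}

\subsection{}\label{arakawa}
The vectors whose fields vanish on a given module form an ideal. Combining the theorem with
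Corollary~\ref{restr} we obtain the following.

\begin{cor}
Let $k$ be admissible.

(i) A restricted module of level $k$ is a $V_k(\fg)$-module if and only if it is a
$V_{k_\fa}(\fa^{(1)})$-module for every positive $\fa$.

(ii) A module of level $k$ in $\CO$ is a $V_k(\fg)$-module if and only if all its simple subquotients are.

(iii) A module $L(\lambda)$ of level $k$ is a $V_k(\fg)$-module if and only if, for every positive $\fa$,
it is $\fa$-snowflake and $\Delta_\fa(\lambda)\cong\Delta_\fa(k\Lambda_0)$.
\end{cor}

The condition in (iii) is a finite check on $\lambda$: by Proposition~\ref{criterion} it is enough to
compute, using~\eqref{rule}, one weight $\nu_C$ for each simple root of $\Delta_\fa(\lambda)$.

\section{Rationality}\label{secR}
We say that $\CO$ is semisimple if all $V_k(\fg)$-modules in $\CO$ are completely reducible.

\subsection{Non-admissible levels}
Let $M(i)$ be the Verma module over $\fsl_2$ with the highest weight $i\in\ZZ$. The indecomposable modules with
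integral weights in $\CO(\fsl_2)$ are listed in~\cite[2.2.4]{GS}. It follows from this list that a self-dual
module with an injective action of $f$ is a sum of the $M(i)$ with $i\le-1$ and of the projective modules $P(i)$ of length three.
The module $M(-1)$ is projective, and the Casimir operator is not semisimple on $P(i)$, see~\cite[3.12]{Hu}.

\subsubsection{}\label{completion}
\begin{lem}
Assume that $\CO$ is semisimple. Let $L$ be a simple $V_k(\fg)$-module in $\CO$, and let $\alpha\in\Sigma_C$ be an integral root
with $\pr{\nu_C}\alpha\le0$. Then $L_C$ has no $\fsl_2(\alpha)$-direct summands $M(i)$ with $i\le-2$. In particular,
$\pr{\nu_C}\alpha=0$.
\end{lem}
\begin{proof}
The element $f$ acts injectively on $L_C$, so $L_C\subset\cC_0(L_C)\subset L_C[f^{-1}]$, and each non-zero
submodule of $\cC_0(L_C)$ contains $L_C$. The module $\cC_0(L_C)$ lies in $\CO^{inf}$ for $\Sigma_C$, since $e$ acts locally
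finitely and the weights are bounded above modulo $\ZZ\alpha$. It is a $V_k(\fg)$-module by Lemma~\ref{enright}.
Transporting its cyclic submodules to $C_0$, we see that they are completely reducible. Hence $\cC_0(L_C)=L_C$. On the
other hand, $\cC_0(M(i))=M(-2-i)\ne M(i)$ for $i\le-2$. Finally, the highest weight vector generates a direct
summand $M(i)$ with $i=\pr{\nu_C}\alpha-1$.
\end{proof}

\subsubsection{}\label{necessary}
\begin{prop}
If $\CO$ is semisimple, then $k$ is admissible and $\dg\ne\psl(n|n)$.
\end{prop}
\begin{proof}
If there are no positive ideals, then $I(k)=0$ by Theorem~\ref{ideal}, and $M(k\Lambda_0)$ is a $V_k(\fg)$-module which is not
completely reducible. So a positive ideal exists. Put $L:=L(k\Lambda_0)$.

Let $\dg=\psl(n|n)$. By symmetry we may assume that $k=p/u>0$. Then $\alpha:=u\delta-\delta_1+\delta_n\in\Pi(L)$. For the base
$(\ve\delta)^n$ the vector $\dot\rho$ is orthogonal to $\dot\Delta$, so no root with $j\ne0$ is orthogonal to
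$k\Lambda_0+\dot\rho$. There is a generic point $y\in\ol A$ with $\alpha(y)=0$ to which this base is adapted. Moving from $0$ to $y$ we
reach a chamber with $\alpha\in\Sigma_C$ and $\pr{\nu_C}\alpha=-p<0$. This contradicts Lemma~\ref{completion}.

Now suppose that $k$ is not admissible. By Proposition~\ref{admlevel} the ideal $\fb$ is positive and $L$ is not dominant
at $\alpha:=\alpha_0'$. Note that $\alpha/2\notin\Delta$: otherwise $\dg=\osp(1|2)$ and $u_\fb$ is even, and then $k$ is admissible.
Let $\alpha'$ be a simple root of $\fb$ with $(\alpha|\alpha')\ne0$. If $\fb$ has rank at least two, take a generic point $x$
of the face $\alpha=\alpha'=0$ of $\ol A$ and a chamber $C$ touching $x$ with $\alpha\in\Sigma_C$; let $\fm$ be generated by
$\fh$ and the root spaces of $\Delta_x$. If $\fb$ has rank one, then $\dg$ is $\fsl_2$ or $\osp(1|2)$; in this case take
$\fm:=\fg$ and the chamber with $\alpha\in\Sigma_C$.

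In both cases $\fm$ has two simple roots $\alpha,\gamma$ and no isotropic roots. So $\nu:=\nu_C$ is also the weight of a chamber
with a facet on the wall of $\alpha'$, which gives $\pr\nu{\alpha'}>0$. By Lemma~\ref{completion} one has $(\nu|\alpha)=0$.

Let $M$ be the Verma $\fm$-module with the highest weight $\nu-\rho_C$ and let $M'$ be its maximal submodule. Denote by $M_s$
and $M'_s$ their parts with weights in $\nu-\rho_C-s\gamma+\ZZ\alpha$. Over $\fsl_2(\alpha)$ the module $M_s$ is the tensor
product of $M(-1)$ and a finite-dimensional module, so it is a sum of copies of $M(-1)$ and of the $P(i)$. The quotient
$M_s/M'_s$ is a self-dual direct summand of $L_C$. By Lemma~\ref{completion} it is projective. Hence $M'_s$ is a direct summand of $M_s$.

Since $\pr\nu{\alpha'}>0$, the module $M'$ contains a singular vector of weight $r_{\alpha'}\nu-\rho_C$, see~\cite{KK},
\cite[1.13.2]{GS}. Let $s>0$ be minimal with $M'_s\ne0$. Then $M'_s$ is annihilated by all positive root spaces of $\fm$ other than
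$\fg_\alpha$. The Casimir operator of $\fm$ is scalar on $M$, so that of $\fsl_2(\alpha)$ is scalar on $M'_s$. Thus
$M'_s$ is a sum of copies of $M(-1)$, and it contains an $\fm$-singular vector of weight $\nu-s\gamma'-\rho_C$, where $\gamma'$ is
the projection of $\gamma$ to $\alpha^\perp$. Write $r_{\alpha'}\nu=\nu-s'\gamma'-c\alpha$; then $s'\ge s$ and $c\ne0$. The weights
$\nu$, $\nu-s\gamma'$ and $r_{\alpha'}\nu$ have equal square lengths, so
$$2(\nu|\gamma')=s(\gamma'|\gamma'),\qquad 2s'(\nu|\gamma')=s'^2(\gamma'|\gamma')+c^2(\alpha|\alpha).$$
Hence $s'(s-s')(\gamma'|\gamma')=c^2(\alpha|\alpha)$. This is impossible, since $(\gamma'|\gamma')/(\alpha|\alpha)\ge0$.
\end{proof}

\subsection{Families of modules}\label{family}
Let $k$ be admissible, and let $\dg\ne\psl(n|n)$ have isotropic roots. We choose a Levi subalgebra $\fl\subset\dg$ which is
obtained by removing one simple root from a base and contains all positive ideals:
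\begin{itemize}
\item[--] of type $\fsl(m|n-1)$ for $\fsl_m\subset\fsl(m|n)$;
\item[--] of type $\osp(m|2n-2)$ for $\fso_m\subset\osp(m|2n)$, and of type $\osp(m-2|2n)$ for $\fsp_{2n}\subset\osp(m|2n)$;
\item[--] of type $\fso_7$, $G_2$ or $\fsl_2\times\fsl_2$ if this is the sum of the positive ideals of
$F(4)$, $G(3)$ or $D(2|1;a)$;
\item[--] of type $D(2|1;2)$, $\osp(3|2)$ or $\fsl(2|1)$ if the only positive ideal of
$F(4)$, $G(3)$ or $D(2|1;a)$ is $\fsl_2$.
\end{itemize}
Let $F_\fl$ be the function $F$ for $\fl$. In the first three cases $F_\fl(\vt^\vee)$ is given by the table in~\ref{table}.
In the last case it equals $-1$, $-\frac12$ and $0$ respectively, so it is less than $p_\fa$.

\begin{prop}
If $p_\fa>F_\fl(\vt^\vee)$ for every positive $\fa$, then $V_k(\fg)$ has a one-parameter family of simple modules in $\CO$, and
$\CO$ is not semisimple.
\end{prop}
\begin{proof}
Let $\gamma$ be the removed simple root and let $\xi\in\dot\fh^*$ be a non-zero vector orthogonal to the roots of $\fl$. Then $(\xi|\gamma)\ne0$.
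For $z\in\CC$ let $L_z$ be the simple module with the highest weight $\lambda_z:=k\Lambda_0+z\xi$. This weight does not change under the
odd reflections in $\fl$. For a positive $\fa$ one has $\Delta_\fa(L_z)=\Delta_\fa(k\Lambda_0)$, and $L_z$ is locally finite
over $\fa$. Choosing the base of $\fl$ adapted to $\vt^\vee$, we get a standard chamber with
$\pr{\nu_C}{\alpha_0'}=p_\fa-F_\fl(\vt^\vee)>0$. By Corollary~\ref{arakawa} each $L_z$ is a $V_k(\fg)$-module.

Let $J$ be as in~\ref{enright}. If we identify $M(\lambda_z)$ with $U(\fn^-)$, then the submodule $JM(\lambda_z)$ is spanned by
weight vectors which depend polynomially on $z$. The weight spaces $\lambda_z$ and $\lambda_z-\gamma$ of $M(\lambda_z)$ are
one-dimensional, and for $z\ne0$ both survive in $L_z$. So $JM(\lambda_z)$ has zero components in these spaces for all
$z\neq0$, and hence for $z=0$. Thus $M(\lambda_0)/JM(\lambda_0)$ is a highest weight $V_k(\fg)$-module with a non-zero singular vector
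of weight $\lambda_0-\gamma$. It is not completely reducible.
\end{proof}

\subsection{The levels (b)--(f)}\label{rigid}
In this subsection $(\dg,k)$ is one of the pairs (b)--(f) of Theorem~\ref{main}. By the table in~\ref{table} these are exactly the
pairs as in~\ref{family} with $p_\fa>F(\vt^\vee)$ for all positive $\fa$ and
\begin{equation}\label{small}
p_\fa\le F_\fl(\vt^\vee)\quad\text{for some positive }\fa .
\end{equation}
For these pairs the form $b=\kappa^{-1}(-|-)$ is real and is negative definite on $E^-$, and $E^+$ is the sum of the $E_\fa$ with
positive $\fa$. We identify $E^*$ with $E$ by means of $b$, and extend $b$ bilinearly to $\dot\fh^*$. Note that an isotropic
subspace of $E$ projects injectively to $E^-$.

By Corollary~\ref{arakawa}, Section~\ref{secB} applies to every simple $V_k(\fg)$-module $L$ in $\CO$. We take
$x^-\in A^-$ {\em generic}, that is, outside a countable union of proper affine subspaces depending on the modules considered.
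Let $x,\nu,S,\mu$ be as in Proposition~\ref{balanced}.

\subsubsection{}\label{maximal}
\begin{lem}
One has $x\in A$, $|S|=\dim E^-$ and $\dot\mu=x$.
\end{lem}
\begin{proof}
Since $\dot\mu^+=x^+$, for $\beta\in\Delta_x$ we have
\begin{equation}\label{orth}
(\mu|\beta)=0\ \Longrightarrow\ b(\dot\mu^--x^-,\dot\beta^-)=0 .
\end{equation}

Suppose that some $\alpha\in\Pi^+$ vanishes at $x$. For each such $\alpha$ one has $(\mu|\alpha)=0$ by~\eqref{eqpoint}. By
Lemma~\ref{boundary} and the inequalities $0<t_\beta<1$, all weights in Proposition~\ref{balanced}~(a) are orthogonal to $\alpha$.
So $\nu$ and $S$ are orthogonal to all integral roots in $\Delta_x$. Lemma~\ref{boundary} provides an isotropic
$\beta\in\Delta_x$ with $(\nu|\beta)=0$ and $(\beta|\alpha)\ne0$. This root is orthogonal to $S$: otherwise Lemma~\ref{local}~(ii)
gives an integral root in $\Delta_x$ which is not orthogonal to $S$. Hence $S\cup\{\beta\}$ is a linearly independent isotropic set,
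orthogonal to $\mu$. In the span of its projection to $E^-$ take $\xi\ne0$ orthogonal to $S$. By~\eqref{orth} one has
$b(x^-,\xi)=b(\dot\nu,\xi)$. There are countably many possibilities for $\nu,S,\beta$, so $x^-$ is not generic. Thus $x\in A$.

Suppose that $|S|<\dim E^-$. Then there is a root subsystem $R\subset\dot\Delta\cap E^+$ orthogonal to $S$ of the following type:
$\fsl_{N+1}$ in case (b); $\fso_{N+2}$ in case (c) with $p>0$; $\fsp_{2n'}$ with $n':=n-\lfloor m/2\rfloor+1$ in case (c) with $p<0$.
Indeed, each root of $S$ involves only one coordinate of the positive ideal. In cases (d)--(f) the set $S$ is empty and we take
$R:=\dot\Delta\cap E^+$.

Consider the integral roots $\alpha$ with $\dot\alpha\in R$. For them $\pr\nu\alpha=\pr\mu\alpha\ne0$, because $x\in A$. Since
$\Delta_\fa(L)\cong\Delta_\fa(k\Lambda_0)$, these roots form an affine root system (one for each component of $R$) of the kind
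described in~\ref{table}. Choose its simple roots $\alpha_i$ so that $\pr\nu{\alpha_i}>0$. Then $p_\fa$ is the sum of the numbers
$\pr\nu{\alpha_i}$ with positive integer coefficients. These coefficients add up to the dual Coxeter number of $R$ in the principal case and to its Coxeter number
in the subprincipal case. The numbers $\pr\nu{\alpha_i}$ are integers, with one exception: for $\fsp_{2n'}$ with odd $m$ they may be half-integers
on the long roots, whose coefficients add up to $2$. We obtain the following bounds (principal; subprincipal):
$$\begin{array}{ll}
\fsl_{N+1}:\ p_\fa\ge N+1;&\fso_{N+2}:\ p_\fa\ge N;\ \ p_\fa\ge N+1;\\
\fsp_{2n'},\ m\text{ even}:\ p_\fa\ge n'+1;\ \ p_\fa\ge 2n';\quad&\fsp_{2n'},\ m\text{ odd}:\ p_\fa\ge n';\ \ p_\fa\ge2n'-1;\\
\fso_7:\ p_\fa\ge5;\ \ p_\fa\ge6;&G_2:\ p_\fa\ge4;\ \ p_\fa\ge6.
\end{array}$$
For the ideals $\fsl_2\subset D(2|1;a)$ and $\fso_3\subset\osp(3|2)$ we get $p_\fa\ge2$. Since $2n'=2-N$ for even $m$ and
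$2n'=3-N$ for odd $m$, each of these bounds exceeds $F_\fl(\vt^\vee)$. This contradicts~\eqref{small}.

Hence the projection of $S$ spans $E^-$, and~\eqref{orth} gives $\dot\mu^-=x^-$.
\end{proof}

\subsubsection{}\label{rational}
\begin{prop}
The vertex superalgebra $V_k(\fg)$ is rational in $\CO$.
\end{prop}
\begin{proof}
{\em Finiteness.} For a positive $\fa$ there are finitely many possibilities for $\Delta_\fa(L)$, see~\cite[4.8.1]{GS}, and each $A^+$ is
bounded. Taking $x^-$ close to $0$, we see that $x$ lies in a bounded set which does not depend on $L$. So $S$ and the chamber $C$
with $\nu=\nu_C$ run through finite sets, and $\dot\nu=x-\sum t_\beta\dot\beta$ is bounded. The vector $\dot\nu$ is determined by the numbers
$\pr\nu\alpha\in\frac12\ZZ$, $\alpha\in\Pi^+$, and the conditions $(\nu|S)=0$. Thus there are finitely many pairs $(C,\dot\nu_C)$, and such a pair
determines $L$.

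{\em Extensions.} Suppose that simple modules $L,L'$ admit a non-split extension. Then $L\not\cong L'$, because $\fh$ acts diagonally,
and they have the same alcove. The transport of the extension to a chamber $C$ does not split, so either it or its dual is a highest weight
module. By Lemma~\ref{transport}, for each $C$,
\begin{equation}\label{alter}
\phi_{L'}\le\Ree\nu_C\ \text{ on }\ol A\qquad\text{or}\qquad\phi_L\le\Ree\nu'_C\ \text{ on }\ol A,
\end{equation}
where primes refer to $L'$. Moreover, $(\nu|\nu)=(\nu'|\nu')$. Use the same generic $x^-$ for both modules, and set
$q(y):=\Ree\frac{(\nu|\nu)}{2\kappa}+\frac12b(y,y)$. Lemma~\ref{maximal} and~\eqref{eqbal} give, for $y=y^++x^-\in\ol A$,
$$\phi_L(y)\le\Ree\mu(y)=q(y)-\tfrac12|y^+-x^+|^2,\qquad\phi_L(x)=q(x),$$
and similarly for $L'$.

Assume that $x\ne x'$. Then $\phi_{L'}(x)<q(x)=\phi_L(x)$. So the second case of~\eqref{alter} is impossible for the chambers touching
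$x$. The first case gives $\phi_{L'}\le\Ree\mu$, whence $\phi_{L'}(x')<q(x')$, a contradiction. Therefore $x=x'$ and $\mu=\mu'$.

The affine spaces $\nu+\RR S$ and $\nu'+\RR S'$ have dimension $\dim E^-$ and contain $\mu$. If they were different, then $x^-=\dot\mu^-$ would
lie in the projection of their intersection and would not be generic. So they coincide, and $S'$ equals $S$ up to signs. One has
$\nu-\nu'\in\ZZ\Delta\cap\RR S=\ZZ S$. (The last equality is clear in the coordinates $\ve_i,\delta_j$ for the classical algebras. Otherwise $S$ consists
of one root, which is simple for some chamber.) Thus the cubes $\nu+\sum_{S}[0,1]\beta$ and $\nu'+\sum_{S'}[0,1]\beta$ are cells of the same lattice.
Both contain $\mu$ in the interior, so they are equal. Since $|S|=\dim E^-$, Lemma~\ref{local}~(iii) shows that the vertices of this cube are
all the weights of the chambers touching $x$, for $L$ and for $L'$. Hence $\phi_L=\phi_{L'}$ near $x$, so $\nu_C=\nu'_C$ for these chambers and
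$L\cong L'$, a contradiction.

Finally, a $V_k(\fg)$-module in $\CO$ is the direct sum of the generalized eigenspaces of the Casimir operator. Since $\kappa\ne0$, each of them has only
finitely many non-isomorphic simple subquotients, so it has finite length. By the above it is completely reducible.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Assume that $\CO$ is semisimple. By Proposition~\ref{necessary} the level is admissible and $\dg\ne\psl(n|n)$. If there are no isotropic
roots, then all $\nu_C$ are equal, our notion of admissibility is the usual one, and we get~(a). Otherwise
Proposition~\ref{family} gives~\eqref{small}, so we are in one of the cases (b)--(f). Conversely, $V_k(\fg)$ is rational in $\CO$ by~\cite{A}
and~\cite[5.3]{GS} in case (a), and by Proposition~\ref{rational} in cases (b)--(f). \qed

\section{Index of Notations}
\noindent\ref{main2}\quad $k_\fa$, $\kappa_\fa$, positive ideal, admissible level;

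\noindent\ref{notat}\quad $\kappa$, $I(k)$, $\Delta$, $E$, $E_\fa$, $E^\pm$, $b$, $\nu(x)$;\qquad
\ref{rhostar}\quad $F$, $\rho_*$, $\fb$, $y_*$, $N$;

\noindent\ref{chambers}\quad $\Sigma_C$, $\rho_C$, $M_C[\nu]$, $L_C[\nu]$, $\Delta_\fa(L)$, $\Pi(L)$, $A$;\qquad
\ref{enright}\quad $\cD_a$, $\cC_a$, $J$;

\noindent\ref{transport}\quad $L_C$, $\nu_C$, $\phi_L$;\qquad
\ref{snow}\quad dominant at $\alpha$, $\fa$-snowflake;

\noindent\ref{table}\quad $u_\fa$, $p_\fa$, $\vt$, $j_0$, $\alpha'_0$;\qquad
\ref{secB}\quad $\Pi^+$, $\Delta_x$, balanced weight;\qquad
\ref{family}\quad $\fl$, $F_\fl$.

\end{document}
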